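# Subconvexity for GL(3)×GL(2) L-functions in the level aspect

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\pi$ be a fixed cuspidal representation of $\mathrm{GL}(3)$ of level one, and let $f$ be a holomorphic or Maass newform on $\Gamma_0(q)$ with trivial nebentypus. We prove that $L(\frac12,\pi\times f)\ll q^{3/4-1/72+\varepsilon}$ for every level $q$. In particular this settles the case of prime level, for which we also obtain a power saving in the second moment. The main tool is a new large sieve inequality for Kloosterman sums with arbitrary coefficients attached to the moduli.

## 1. Introduction

Let $\pi$ be a cuspidal automorphic representation of $\mathrm{PGL}_3$ over $\mathbb Q$, unramified at all finite primes, with Hecke eigenvalues $A(\nu,n)$. Fix $\Lambda\ge1$. Let $\mathcal F(q)$ be the set of newforms of level $q$ and trivial nebentypus that are holomorphic of weight at most $\Lambda$, or Maass of eigenvalue at most $\Lambda$. For $f\in\mathcal F(q)$, the degree six $L$-function
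$$L(s,\pi\times f)=\sum_{(\nu,q)=1}\sum_{n\ge1}\frac{A(\nu,n)\lambda_f(n)}{(\nu^2n)^s}$$
has conductor $q^3$. The convexity bound on the critical line is $q^{3/4+\varepsilon}$.

**Theorem 1.** For every $q\ge1$, $f\in\mathcal F(q)$ and $|t|\le\Lambda$,
$$L(\tfrac12+it,\pi\times f)\ll_{\pi,\Lambda,\varepsilon}q^{\frac34-\frac1{72}+\varepsilon}.$$

**Theorem 2.** If $q$ is prime and $|t|\le\Lambda$, then
$$\sum_{f\in\mathcal F(q)}|L(\tfrac12+it,\pi\times f)|^2\ll_{\pi,\Lambda,\varepsilon}q^{\frac32-\frac1{36}+\varepsilon}.$$

Neither self-duality nor the Ramanujan conjecture is assumed. The theorems apply to all Hecke–Maass cusp forms for $\mathrm{SL}_3(\mathbb Z)$, and to $\pi=\mathrm{sym}^2g$ for any cuspidal eigenform $g$ of level one. We do not treat nontrivial nebentypus.

### Previous results

For $\mathrm{GL}(2)\times\mathrm{GL}(2)$ with one form fixed, level aspect subconvexity is due to Kowalski–Michel–VanderKam, Michel, Harcos–Michel and Michel–Venkatesh. Aggarwal, Kumar, Kwan, Leung, Li and Young [AK+] gave a new proof for prime level, saving $q^{1/524}$, by reducing the problem to a bilinear form with arbitrary coefficients. That paper was our starting point. Humphries and Yang [HY] have since obtained the saving $q^{1/64}$.

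For $\mathrm{GL}(3)\times\mathrm{GL}(2)$, subconvexity is known in the spectral aspect (Li [Li], Kumar [Ku]), the $t$-aspect (Munshi [Mu1]) and the twist aspect (Blomer [Bl], Sharma [Sh]). In the level aspect the following was known.

- Khan [Kh] treated self-dual $\pi$ and holomorphic $f$ of prime level, *conditionally* on an unproved lower bound for an amplifier.
- Kumar, Munshi and Singh [KMS] treated a hybrid range in which the levels of both forms grow.
- Munshi [Mu2] treated fixed $\pi$ and levels $q=p^j$ with $j\ge2$. See also the account in [Mi, §1].

To my knowledge, for fixed $\pi$ and prime or general squarefree $q$, no unconditional power saving over convexity was known. For the moment in Theorem 2, the known bound was $q^{3/2+\varepsilon}$, from the spectral large sieve.

### The main tool

For a sequence $\alpha$, write $\|\alpha\|$ for its $\ell^2$-norm and put $\|\alpha\|_*=\sup_\theta|\sum_c\alpha_ce(c\theta)|$.

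**Theorem 3.** Let $a\ge1$ be an integer, $H>0$, $Q\ge1$ and $Z=2+a+H+Q$. Let $\omega$ be smooth and supported on $\frac12\le|X|\le2$, with $\omega^{(j)}\ll_j1$. Put
$$J(k,c)=\int\omega(X)\,e\Big(\frac{kHX}{c^2}+\frac a{HX}\Big)dX.$$
Then for any complex numbers $\alpha_c$ supported on $Q/2\le c\le2Q$,
$$\sum_{k\in\mathbb Z}\Big|\sum_c\alpha_c\frac{S(k,a;c)}cJ(k,c)\Big|^2\ll_\varepsilon Z^\varepsilon\Big(1+\frac QH\Big)\Big((1+H)^{\frac{17}{36}}\|\alpha\|^2+(1+H)^{\frac19}\|\alpha\|\|\alpha\|_*\Big).$$

The critical case is $a\asymp H\asymp Q\asymp q$. There Weil's bound gives $q\|\alpha\|^2$. Poisson summation, reciprocity and the multiplicative large sieve lead to a sum over moduli $h\ll H$, and give the exponent $\frac12$ in place of $\frac{17}{36}$. This corresponds exactly to convexity.

The new idea is a positivity argument (Proposition 6). For any auxiliary prime $r$, it allows us to restrict to moduli $rh$ while keeping only the characters modulo $h$. The resulting off-diagonal term has the same apparent size as before, but it now oscillates as $r$ varies. Averaging over an auxiliary prime is in the spirit of [DFI], but no Hecke amplifier is involved.

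We pass from $L$-values to Theorem 3 through a form of the reciprocity of Blomer and Khan [BK]. As in the work of Nunes [Nu] and Yang [Ya], we derive it from a Weyl element of $\mathrm{GL}(3)$.

**Notation.** We write $X\preccurlyeq Y$ if $X\ll_\varepsilon Z^\varepsilon Y$ for all $\varepsilon>0$. In §§2–4, $Z$ is as in Theorem 3. In §§5–7, $Z=2q$. The number $\eta>0$ is arbitrarily small, and factors $Z^{O(\eta)}$ are absorbed in $\preccurlyeq$. The letter $p$ denotes a prime, $\tau$ is the divisor function, and $n\sim N$ means $N\le n<2N$.

## 2. Twisted Kloosterman sums

For a character $\psi$ whose modulus divides $n$, put
$$S_\psi(b;n)=\sum_{x\in(\mathbb Z/n)^\times}\psi(x)\,e\Big(\frac{b(x+\bar x)}n\Big).$$
Then $\overline{S_\psi(b;n)}=S_\psi(-b;n)$, and for coprime moduli
$$S_{\psi_1\psi_2}(b;n_1n_2)=S_{\psi_1}(b\bar n_2;n_1)\,S_{\psi_2}(b\bar n_1;n_2).$$

Define a multiplicative function $\mathcal E\ge1$ by
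$$\mathcal E(p^j)=p^{j/2}\ \text{ if } p\mid a,\qquad \mathcal E(p^j)=\max(1,p^{j/2-1})\ \text{ if }p\nmid a.$$
Let $\mathcal U$ be the set of $u\ge1$ such that every $p\mid u$ satisfies $p\mid a$ or $p^2\mid u$. Each $h\geq1$ factors uniquely as $h=uv$ with $u\in\mathcal U$ and $v$ squarefree and coprime to $au$. In this factorization $\mathcal E(h)=\mathcal E(u)$.

**Lemma 4.** If $(b,n)=1$, then $|S_\psi(ab;n)|\le\tau(n)\sqrt n\,\mathcal E(n)$. Moreover,
$$\sum_{u\in\mathcal U,\ u\le Z^{O(1)}}\mathcal E(u)u^{-1/2}\preccurlyeq1.\tag{2.1}$$

*Proof.* For the first claim we may assume $n=p^j$. If $p\mid a$ the bound is trivial. If $p\nmid a$ and $j=1$, it is Weil's bound.

Suppose $p\nmid a$ and $j\ge2$. Replace $x$ by $x(1+p^{j-1}y)$ and average over $y\bmod p$. Only those $x$ with $ab(x-\bar x)+\beta\equiv0\pmod p$ survive, where $\beta$ depends only on $\psi$. There are at most $2p^{j-1}$ of them.

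For (2.1), note that $\mathcal E(u)u^{-1/2}=\prod_{p\mid u,\,p\nmid a}p^{-1}$. By Rankin's trick the sum is at most
$$Z^{O(\varepsilon)}\prod_{p\mid a}(1-p^{-\varepsilon})^{-1}\prod_p\Big(1+\frac1p\sum_{j\ge2}p^{-j\varepsilon}\Big)\ll Z^{O(\varepsilon)}.\qquad\square$$

Set
$$R=C_\eta Z^\eta(1+H)^{1/9},$$
and let $\mathcal R$ be the set of primes $r\sim R$ not dividing $a$. If the constant $C_\eta$ is large enough, then $|\mathcal R|\gg R/\log R$. We write $\mathbb E_r$ for the average over $\mathcal R$.

**Lemma 5.** Fix a sign, and let $x_{r,h}\ll1$ be arbitrary complex numbers. For $\psi\bmod h$ put
$$\Omega(h,\psi)=\frac{|\mathbb E_r\,x_{r,h}S_\psi(\pm a;rh)|}{\sqrt{Rh}\;\mathcal E(h)}.$$
For $h\sim N\le Z^{O(1)}$ we have $\Omega(h,\psi)\preccurlyeq1$, and
$$\sum_{h\sim N}\sum_{\psi\bmod h}\Omega(h,\psi)^8\preccurlyeq N^2\big(R^{-4}+N^{-1/2}\big).$$

*Proof.* Since $\mathcal E(rh)\le\sqrt r\,\mathcal E(h)$, the primes $r\mid h$ contribute $\preccurlyeq R^{-1/2}$ to $\Omega$. We may therefore discard them. The first claim then follows from Lemma 4.

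We use the following theorem of Adolphson–Sperber [AS] and Denef–Loeser [DL, Theorem 1.3]. Let $P$ be a Laurent polynomial in $n$ variables over $\mathbb F_p$ whose Newton polytope has $0$ in its interior. Suppose that for every proper face, the part of $P$ supported on that face has no critical point in $(\overline{\mathbb F}_p^\times)^n$. Then
$$\Big|\sum_{x\in(\mathbb F_p^\times)^n}e(P(x)/p)\Big|\le n!\,\mathrm{Vol}\cdot p^{n/2},$$
where Vol is the volume of the polytope.

We apply this with $n=7$ to
$$\mathcal S(b;p)=\sum_{x_1\cdots x_8=1}e\Big(\frac1p\sum_{i=1}^8b_i(x_i+\bar x_i)\Big),\qquad b_i\in\mathbb F_p^\times.$$
The exponent vectors are $\pm\mathbf e_1,\dots,\pm\mathbf e_8$, where $\mathbf e_1,\dots,\mathbf e_7$ is a basis of $\mathbb Z^7$ and $\sum_{i=1}^8\mathbf e_i=0$. A proper face carries a polynomial $\sum_{i\in I}b_ix_i^{\epsilon_i}$ with $\epsilon_i=\pm1$. At a critical point,
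$$\sum_{i\in I}\epsilon_ib_ix_i^{\epsilon_i}\,\mathbf e_i=0.$$
This forces $I=\{1,\dots,8\}$, and all the $\epsilon_ib_ix_i^{\epsilon_i}$ must be equal. The real linear form that equals $1$ on the face vanishes on $\sum\mathbf e_i=0$, so $\sum\epsilon_i=0$. Now $\prod x_i=1$ gives $\prod_{\epsilon_i=1}b_i=\prod_{\epsilon_i=-1}b_i$.

Hence $\mathcal S(b;p)\ll p^{7/2}$ unless the product of some four of the $b_i$ equals the product of the other four. In all cases Weil's bound gives
$$\mathcal S(b;p)=\frac1{p-1}\sum_{\psi\bmod p}\prod_{i=1}^8S_\psi(b_i;p)\ll p^4.\tag{2.2}$$

Now write $h=uv$ as above. For $r\nmid h$,
$$S_\psi(\pm a;rh)=S_{\psi_u}(\pm a\bar v;ru)\prod_{p\mid v}S_{\psi_p}\big(\pm a\,\overline{rh/p};p\big).$$
The first factor is $\preccurlyeq\sqrt{Ru}\,\mathcal E(h)$ and is independent of the $\psi_p$. Expand the eighth power and average over the $\psi_p$. By (2.2) this produces $\prod_{p\mid v}\mathcal S(b;p)$ with $b_i=\pm a\,\overline{r_ih/p}$. Put
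$$\Delta=\prod_{|I|=4}\Big(\prod_{i\in I}r_i^2-\prod_{i\notin I}r_i^2\Big).$$
Then $\mathcal S(b;p)\ll p^{7/2}(p,\Delta)^{1/2}$, and so
$$\sum_{\psi\bmod h}\Omega(h,\psi)^8\preccurlyeq N\,\mathbb E_{r_1,\dots,r_8}\Big(\frac{(v,\Delta)}v\Big)^{1/2}.$$
By unique factorization, the tuples with $\Delta=0$ have proportion $\preccurlyeq R^{-4}$. For $\Delta\ne0$, (2.1) gives
$$\sum_{h\sim N}\Big(\frac{(v,\Delta)}v\Big)^{1/2}\ll\tau(|\Delta|)\sum_{u\in\mathcal U,\,u\le2N}\Big(\frac Nu\Big)^{1/2}\preccurlyeq N^{1/2}.\qquad\square$$

## 3. The positivity argument

Let $\mathcal N$ be the left side of the inequality in Theorem 3. For $h\ne0$ and $\rho>0$ define
$$v_h(\rho)=\rho\int e\Big(\frac{a(s+1/s)}h\Big)\omega(X)\overline{\omega(\rho sX)}\,dX,\qquad s=\rho+\frac h{HX}.$$

**Proposition 6.** For every prime $r$,
$$\frac{H\mathcal N}{r+1}\le r\|\omega\|_2^2\sum_cc|\alpha_c|^2+\sum_{h\ne0}\ \sum_{\delta\in(\mathbb Z/rh)^\times}e\Big(-\frac{a(\delta+\bar\delta)}{rh}\Big)\sum_{c'\equiv\delta c\ (\mathrm{mod}\ h)}\alpha_c\overline{\alpha_{c'}}\,v_{rh}\Big(\frac{c'}c\Big).$$

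The point is that the last congruence is modulo $h$, not modulo $rh$.

*Proof.* For a reduced fraction $b/c$ with $c\ge1$, choose $\gamma=\begin{pmatrix}b&*\\c&d\end{pmatrix}\in\mathrm{SL}_2(\mathbb Z)$ and put
$$\Phi_{b/c}(x)=c\;e\Big(\frac{ad}c+\frac a{c(cx-b)}\Big)\,\omega\Big(\frac{c(cx-b)}H\Big).$$
The substitution $X=c(cx-b)/H$ gives
$$\int_{\mathbb R}\Phi_{b/c}(x)e(kx)\,dx=\frac Hc\,e\Big(\frac{kb+ad}c\Big)J(k,c).$$
The function $\sum_{b/c\in\mathbb Q}\alpha_c\Phi_{b/c}$ has period one. By Parseval, its mean square is $H^2\mathcal N$.

For any finitely supported sequence $\beta$, define
$$\mathcal P(\beta)=\frac1H\int_0^1\sum_{\mathfrak a\in\mathbb P^1(\mathbb F_r)}\Big|\sum_{(b:c)=\mathfrak a}\beta_c\Phi_{b/c}(x)\Big|^2dx\ \ge0.$$
By Cauchy–Schwarz,
$$H\mathcal N\le(r+1)\mathcal P(\alpha).\tag{3.1}$$

*Step 1: computing $\mathcal P(\beta)$.* Open the square. We obtain a sum over pairs $(b/c,b'/c')$, modulo simultaneous integer translation, such that $h:=bc'-b'c$ is divisible by $r$. The terms with $h=0$ give $\|\omega\|_2^2\sum_c\varphi(c)|\beta_c|^2$.

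For $h\ne0$ write $\gamma^{-1}\gamma'=\begin{pmatrix}\delta&*\\h&\delta'\end{pmatrix}$. Then
$$\delta\delta'\equiv1\pmod h,\qquad c'=\delta c+dh,\qquad c=\delta'c'-d'h.$$
For fixed $c,c',h$, the pairs correspond bijectively to the classes $\delta\in(\mathbb Z/h)^\times$ satisfying
$$c'\equiv\delta c\pmod h,\qquad\gcd\Big(c,\frac{c'-\delta c}h\Big)=1.\tag{3.2}$$
Indeed, changing $d$ by $c$ changes $\delta$ by $-h$. Conversely, $\delta$ determines the bottom row $(c,d)$ of $\gamma$, and then $(b',c')^T=\gamma(\delta,h)^T$.

Put $\rho=c'/c$ and $s=(c'x-b')/(cx-b)$. Then $s=\rho+h/(HX)$ and $c'(c'x-b')/H=\rho sX$. Moreover,
$$\frac dc+\frac1{c(cx-b)}=\frac{s-\delta}h,\qquad\frac{d'}{c'}+\frac1{c'(c'x-b')}=\frac{\delta'-1/s}h.$$
Therefore $\int_{\mathbb R}\Phi_{b/c}\overline{\Phi_{b'/c'}}\,dx=H\,e(-a(\delta+\bar\delta)/h)\,v_h(\rho)$. Thus
$$\mathcal P(\beta)=\|\omega\|_2^2\sum_c\varphi(c)|\beta_c|^2+\sum_{c,c'}\beta_c\overline{\beta_{c'}}\sum_{\substack{h\ne0\\ r\mid h}}v_h\Big(\frac{c'}c\Big)\sum_{\delta:\,(3.2)}e\Big(-\frac{a(\delta+\bar\delta)}h\Big).\tag{3.3}$$

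*Step 2: removing the gcd condition.* Let $\beta^{[m]}_c=\beta_{mc}$. Suppose that $c'\equiv\delta c\pmod h$ and that the gcd in (3.2) equals $m$. Then $m$ divides both $c$ and $c'$, and $(c/m,c'/m,\delta)$ satisfies (3.2). The converse also holds.

The weight $v_h$ depends only on the ratio $c'/c$. Hence $\sum_{m\ge1}\mathcal P(\beta^{[m]})$ is given by (3.3) with the gcd condition deleted, and with $\varphi(c)$ replaced by $\sum_{m\mid c}\varphi(c/m)=c$.

*Step 3: dilation.* Take $\beta_{rc}=\alpha_c$, and let $\beta$ vanish off the multiples of $r$. Then $\beta^{[r]}=\alpha$, so positivity gives
$$\mathcal P(\alpha)\le\sum_{m\ge1}\mathcal P(\beta^{[m]}).$$
Evaluate the right side by Step 2, writing $rc,rc',rh$ in place of $c,c',h$. The congruence $rc'\equiv\delta rc\pmod{rh}$ becomes $c'\equiv\delta c\pmod h$. Together with (3.1), this proves the proposition. $\square$

## 4. Proof of Theorem 3

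For $T\ge1$ put $w_T(t)=(1+|t|/T)^{-2}$. A star on a character sum restricts it to primitive characters. Fix $V\in C_c^\infty(0,\infty)$ with $V=1$ on $[\frac14,4]$.

**Lemma 7.** Let $u\ge1$ be an integer and $D\geq1$. If $\beta$ is supported on $[Y/4,4Y]$, then
$$\sum_{\substack{d\sim D\\u\mid d}}\ \sum_{\chi\bmod d}^*\int\Big|\sum_c\beta_c\chi(c)c^{-it}\Big|^2w_T(t)\,dt\ll\min\Big\{\Big(\frac{D^2T}u+Y\Big)\|\beta\|^2,\ \frac{D^2T}u\|\beta\|_*^2\Big\}.$$

*Proof.* By dyadic summation it suffices to treat $\int_{-T}^T$. By Gauss sums, the sum over $\chi$ is at most
$$\sum_{b\in(\mathbb Z/d)^\times}\Big|\sum_c\beta_ce(bc/d)c^{-it}\Big|^2.$$
The fractions $b/d$ are $\gg u/D^2$ apart, so the first bound is Gallagher's hybrid large sieve [Ga].

There are $O(D^2/u)$ fractions. For the second bound it therefore suffices to show that
$$\int_{-T}^T\Big|\sum_c\beta_cc^{-it}\Big|^2dt\ll T\|\beta\|_*^2.$$
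Let $g$ be a unit vector in $L^2[-T,T]$, and put $\Psi(x)=V(x)\int g(t)(Yx)^{-it}dt$. By Plancherel, $\|\Psi\|_2\ll1$ and $\|\Psi'\|_2\ll T$, so $\|\widehat\Psi\|_1\ll\sqrt T$. Hence $\sum_c\beta_c\Psi(c/Y)\ll\sqrt T\|\beta\|_*$, and the claim follows by duality. $\square$

Averaging Proposition 6 over $r\in\mathcal R$ gives
$$H\mathcal N\ll R^2Q\|\alpha\|^2+R|\mathcal O|,\tag{4.1}$$
where $\mathcal O$ is the average of the sum over $h\ne0$.

**Separating $c$ and $c'$.** We have $c'/c\in[\frac14,4]$. Put $\lambda=rh/H$. Since $\rho sX=\rho^2X+\rho\lambda$, the function $Vv_{rh}$ vanishes unless $|\lambda|\ll1$. In particular, $\mathcal O=0$ unless $H\gg R$.

The operator $\partial_\rho+\lambda^{-1}X^2\partial_X$ annihilates $s$. Integrating by parts in $X$ therefore gives $(Vv_{rh})^{(j)}\ll_j|\lambda|^{-j}$.

Fix the sign of $h$ and a dyadic range $|h|\sim N\ll H/R$. Call the contribution $\mathcal O_N$, and from now on write $h$ for $|h|$. Put
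$$T=\max\Big(1,\frac H{RN}\Big)\asymp\frac H{RN}.$$
By Mellin inversion,
$$V(\rho)v_{\pm rh}(\rho)=\int x_{r,h}(t)\,\rho^{it}\,w_T(t)\,dt\qquad\text{with }x_{r,h}(t)\ll1.$$

**Passing to characters.** If $\delta$ is a unit and $c'\equiv\delta c\pmod h$, then $(c,h)=(c',h)$. Sorting by this gcd gives
$$\sum_{c'\equiv\delta c\ (h)}\alpha_c\overline{\alpha_{c'}}\Big(\frac{c'}c\Big)^{it}=\sum_{g_1\mid h}\frac1{\varphi(h/g_1)}\sum_{\psi\bmod h/g_1}\psi(\delta)\Big|\sum_c\alpha_{g_1c}\psi(c)c^{-it}\Big|^2.$$
The sum over $\delta$ now produces $S_\psi(\mp a;rh)$. Only this factor and $x_{r,h}(t)$ depend on $r$. The average over $r$ therefore has absolute value $\sqrt{Rh}\,\mathcal E(h)\,\Omega_t(h,\psi)$, where $\Omega_t$ is as in Lemma 5 with the coefficients $x_{r,h}(t)$.

Put
$$P_g(\chi,t)=\sum_c\alpha_{gc}\chi(c)c^{-it}.$$
If $\psi$ is induced by the primitive character $\chi\bmod d$, then Möbius inversion gives
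$$\Big|\sum_c\alpha_{g_1c}\psi(c)c^{-it}\Big|^2\preccurlyeq\sum_{g_2\mid h/(g_1d)}|P_{g_1g_2}(\chi,t)|^2.$$
Write $g=g_1g_2$ and $h=gdj$. Then $1/\varphi(h/g_1)\preccurlyeq1/(dj)$, so
$$|\mathcal O_N|\preccurlyeq\sqrt{\frac HT}\sum_{gdj\sim N}\frac{\mathcal E(gdj)}{dj}\sum^*_{\chi\bmod d}\int|P_g(\chi,t)|^2\,\Omega_t(gdj,\chi)\,w_T(t)\,dt.$$

Use $\mathcal E(gdj)\le\sum_{u\in\mathcal U,\,u\mid gdj}\mathcal E(u)$. Factor $u=u_1u_2u_3$ with $u_1\mid g$, $u_2\mid d$ and $u_3\mid j$. Split into dyadic ranges $g\sim G$, $d\sim D$, $j\sim E$, where $GDE\asymp N$. For such a choice of parameters define
$$\langle\Xi\rangle=\frac1{DE}\sum_{g,d,j}\ \sum^*_{\chi\bmod d}\int\Xi\;w_T(t)\,dt,$$
where $g,d,j$ satisfy all these conditions and $gdj\sim N$. By (2.1),
$$|\mathcal O_N|\preccurlyeq\sqrt{H/T}\ \max\ \sqrt u\,\langle|P|^2\Omega\rangle,\tag{4.2}$$
the maximum being over $G,D,E,u_1,u_2,u_3$. We may assume $u_1\ll G$.

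**Three moments.** We have $\sum_g\|\alpha^{[g]}\|^2\preccurlyeq\|\alpha\|^2$ and $\|\alpha^{[g]}\|_*\le\|\alpha\|_*$. Lemma 7 therefore gives
$$\langle|P|^2\rangle\preccurlyeq\frac1{Du_3}\Big(\frac{D^2T}{u_2}\|\alpha\|^2+\min\Big\{\frac QG\|\alpha\|^2,\ \frac{GD^2T}{u_1u_2}\|\alpha\|_*^2\Big\}\Big).$$
Bound the minimum by the geometric mean, and use $u_1DT\ll GDT\asymp H/(RE)$. This yields
$$\langle|P|^2\rangle\preccurlyeq\frac H{RuE}\|\alpha\|^2+\sqrt{\frac{QT}u}\,\|\alpha\|\|\alpha\|_*.\tag{4.3}$$

Next apply the first bound of Lemma 7 to the Dirichlet polynomial $P_g^2$. Since $D^2T\ll H^2/G^2$, we get
$$\langle|P|^4\rangle\preccurlyeq\frac{(H+Q)^2}{DG^2}\|\alpha\|^4.$$
Finally, Lemma 5 gives
$$\langle\Omega^8\rangle\preccurlyeq\frac{TN^2}{DE}\big(R^{-4}+N^{-1/2}\big).$$
Multiplying the last two bounds,
$$\langle|P|^4\rangle\langle\Omega^8\rangle\preccurlyeq(H+Q)^2\,TE\,\big(R^{-4}+N^{-1/2}\big)\|\alpha\|^4.\tag{4.4}$$

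**Conclusion.** If the second term in (4.3) is the larger one, we simply use $\Omega\preccurlyeq1$. Otherwise we use (4.4) and Hölder's inequality in the form
$$\langle|P|^2\Omega\rangle\le\langle|P|^2\rangle^{3/4}\langle|P|^4\rangle^{1/8}\langle\Omega^8\rangle^{1/8}.$$
After multiplication by $\sqrt u$, the exponents of $u$ and $E$ are nonpositive in both cases. Hence
$$\sqrt u\,\langle|P|^2\Omega\rangle\preccurlyeq\Big(\frac HR\Big)^{\frac34}(H+Q)^{\frac14}T^{\frac18}\Big(R^{-\frac12}+\Big(\frac{RT}H\Big)^{\frac1{16}}\Big)\|\alpha\|^2+\sqrt{QT}\,\|\alpha\|\|\alpha\|_*.$$
Insert this into (4.2). The exponents of $T$ are then nonpositive, so
$$\frac{R|\mathcal O|}H\preccurlyeq H^{\frac12}\Big(1+\frac QH\Big)^{\frac14}\Big(R^{-\frac14}+R^{\frac5{16}}H^{-\frac1{16}}\Big)\|\alpha\|^2+R\sqrt{\frac QH}\,\|\alpha\|\|\alpha\|_*.$$
When $\mathcal O\ne0$ we have $H\gg1$. By the choice of $R$, both $R^{-1/4}$ and $R^{5/16}H^{-1/16}$ are then $\preccurlyeq H^{-1/36}$. The first term in (4.1) contributes $\preccurlyeq(1+H)^{2/9}(Q/H)\|\alpha\|^2$ to $\mathcal N$. This proves Theorem 3. $\square$

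## 5. The period

From now on implied constants may depend on $\pi$ and $\Lambda$, and we may assume that $q$ is large. Write $\iota(g)=\mathrm{diag}(g,1)$ for $g\in\mathrm{GL}_2$, and $u_{ij}(x)=1+xE_{ij}$. Let $U_2=\{n(x)\}$ be the upper unipotent subgroup of $\mathrm{GL}_2$, and let $k_\theta$ be the rotation by $\theta$. For $z=x+iy$ put $g_z=n(x)\,\mathrm{diag}(y^{1/2},y^{-1/2})$. Set $A(\pm\nu,\pm n)=A(\nu,n)$.

### Standard facts

Let $F$ be a smooth level one vector in $\pi$, viewed as a function on $\mathbb R^\times\mathrm{GL}_3(\mathbb Z)\backslash\mathrm{GL}_3(\mathbb R)$. Let $W$ be its Whittaker function, so that $W(ug)=e(u_{12}+u_{23})W(g)$ for upper unipotent $u$.

**(a) Rapid decay** [Co]. Let $\lambda(g)$ be the length of a shortest nonzero vector of the lattice $|\det g|^{-1/3}\mathbb Z^3g$. Then $F$ and its right derivatives are $\ll_N\min(1,\lambda(g))^N$ for every $N$.

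**(b) Fourier expansion** [Co]. We have
$$F(g)=\sum_{\gamma\in U_2(\mathbb Z)\backslash\mathrm{SL}_2(\mathbb Z)}\ \sum_{\nu\ge1}\sum_{n\ne0}\frac{A(\nu,n)}{\nu|n|}W\big(\mathrm{diag}(\nu n,\nu,1)\,\iota(\gamma)g\big).\tag{5.1}$$
If $\gamma$ has bottom row $(c,d)$, then replacing $g$ by $u_{13}(x)g$ multiplies the corresponding term by $e(\nu cx)$.

**(c) The Kirillov model.** The integral $\int_{U_2\backslash\mathrm{GL}_2(\mathbb R)}|W\circ\iota|^2$ is a constant multiple of $\|F\|_2^2$ [JS]. Every smooth function on $\mathrm{GL}_2(\mathbb R)$ that transforms by $e(x)$ under $n(x)$ on the left, and has compact support modulo $U_2$, is of the form $W\circ\iota$ [Ja, Proposition 5].

For $k\in\mathrm O(3)$ write $W(Y_1,Y_2;k)=W(\mathrm{diag}(Y_1Y_2,Y_1,1)k)$. Then
$$W(Y_1,Y_2;k)\ll_N|Y_2|^{1/2}(1+|Y_1|+|Y_2|)^{-N}.\tag{5.2}$$
Indeed, a fixed right neighbourhood of $\mathrm{diag}(Y_1Y_2,Y_1)$ has volume $\asymp|Y_2|^{-1}$ in $U_2\backslash\mathrm{GL}_2(\mathbb R)$. So (c) and Sobolev's inequality, applied to $\pi(k)W$, give the case $N=0$. On the diagonal, $E_{12}$ and $E_{23}$ act as multiplication by $2\pi iY_2$ and $2\pi iY_1$, which gives all $N$. Since (5.2) holds for all smooth vectors, it persists after applying $Y_i\partial_{Y_i}$ or differentiating in $k$.

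### The function $\Theta$

View $f\in\mathcal F(q)$, of even weight $\kappa\geq 0$, as a function on $\Gamma_0(q)\backslash\mathrm{SL}_2(\mathbb R)$, normalized by
$$f(g_zk_\theta)=e^{i\kappa\theta}\sum_{n\ne0}\frac{\lambda_f(|n|)}{\sqrt{|n|}}W_f(ny)e(nx).$$
For $y>0$, $W_f(y)$ is $y^{\kappa/2}e^{-2\pi y}$ or $\sqrt y\,K_{it_f}(2\pi y)$.

Given $w_1,w_2\in C_c^\infty(0,\infty)$, use (c) to choose $F$ such that $W\circ\iota$ vanishes on matrices of negative determinant and
$$W(\iota(rg_zk_\theta))=e(x)e^{i\kappa\theta}w_1(r)w_2(y)\qquad(r>0).$$
Define
$$F^\flat(g)=\frac1q\sum_{j\bmod q}F\big(u_{13}(j/q)g\big),\qquad\Theta_s(g)=\int_0^\infty F^\flat(\iota(rg))\,r^{2s-1}\frac{dr}r\quad(g\in\mathrm{SL}_2(\mathbb R)).$$
The function $F^\flat$ is the part of (5.1) with $q\mid\nu c$. Hence $\Theta_s$ is left $\Gamma_0(q)$-invariant and has weight $\kappa$.

The lattice $\mathbb Z^3u_{13}(j/q)\iota(rg)$ has covolume $r^2$. It contains $(0,0,1)$ and $qr\mathbb Z^2g\times\{0\}$. By (a),
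$$F^\flat(\iota(rg))\ll_N\min(1,qr^{1/3},r^{-2/3})^N.$$
Thus $\Theta_s$ is bounded in $g$ and entire in $s$. The function $\Theta(z):=\Theta_{1/2+it}(g_z)$ satisfies
$$\sup_z|\Theta(z)|\ll\log q.\tag{5.3}$$

Inner products are taken on $\Gamma_0(q)\backslash\mathbb H$ with the measure $d\mu=y^{-2}dx\,dy$.

**Lemma 8.** We have
$$\langle\Theta_s,f\rangle=2L(s,\pi\times f)\int_0^\infty w_1(r)r^{2s-1}\frac{dr}r\int_0^\infty w_2(y)W_f(y)\frac{dy}{y^2}.$$

*Proof.* By analytic continuation we may take $\operatorname{Re}s$ large. The terms with a given $\nu$ form a function invariant under $\Gamma_0(q/(q,\nu))$. If $(\nu,q)>1$, this function is orthogonal to the newform $f$.

If $(\nu,q)=1$, then $\gamma$ runs over $U_2(\mathbb Z)\backslash\Gamma_0(q)$, and only $n>0$ contributes. Unfolding gives
$$2\sum_{(\nu,q)=1}\sum_{n\ge1}\frac{A(\nu,n)}{\nu n}\frac{\lambda_f(n)}{\sqrt n}\int w_1(\nu\sqrt n\,r)r^{2s-1}\frac{dr}r\int w_2(ny)W_f(ny)\frac{dy}{y^2}.$$
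Rescaling $r$ and $y$ completes the proof. $\square$

By continuity and compactness, there is a finite set of triples $(\kappa,w_1,w_2)$, depending only on $\Lambda$, with the following property. For every $f\in\mathcal F(q)$ and $|t|\le\Lambda$, one of these triples has the weight of $f$ and makes both integrals in Lemma 8 of size $\gg1$ at $s=\frac12+it$. We may therefore regard $F$ as fixed and assume
$$|L(\tfrac12+it,\pi\times f)|\ll|\langle\Theta,f\rangle|.\tag{5.4}$$

## 6. The mean square of $\Theta$ on horocycles

**Proposition 9.** For $q^{-3}\le y\le1$,
$$\int_0^1|\Theta(x+iy)|^2dx\preccurlyeq y+q^{-19/36}\Big(1+\frac1{qy}\Big).$$

*Proof.* Write $\Theta(x+iy)=\sum_m\Theta_me(mx)$. Put $D_r=\mathrm{diag}(r\sqrt y,r/\sqrt y,1)$ and
$$F_{m,m'}(g)=\int_0^1\!\!\int_0^1F\big(u_{12}(x)u_{13}(x')g\big)\,e(-mx-m'x')\,dx\,dx'.$$
Then
$$\Theta_m=\sum_{q\mid m'}\int_0^\infty F_{m,m'}(D_r)\,r^{2it}\frac{dr}r.$$

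The lattice $\mathbb Z^3u_{12}(x)u_{13}(x')D_r$ contains $(0,r/\sqrt y,0)$ and $(0,0,1)$. Integration by parts and (a) give
$$F_{m,m'}(D_r)\ll_N\big(1+|m|y+|m'|r\sqrt y\big)^{-N}\min\big(1,r^{1/3}y^{-1/2},r^{-2/3}\big)^N.\tag{6.1}$$
In particular, $r\notin[q^{-5},q]$ contributes negligibly.

Let $w\in\mathrm{GL}_3(\mathbb Z)$ be the permutation matrix exchanging the last two coordinates. It conjugates $u_{12}$ to $u_{13}$, so
$$F_{m,m'}(g)=F_{m',m}(wg).\tag{6.2}$$

**Step 1: the terms with $mm'=0$.** By (5.1), $F_{0,0}=0$, and for $m\ne0$
$$F_{m,0}(g)=\sum_{\nu\ne0}\frac{A(\nu,m)}{|\nu m|}W\big(\mathrm{diag}(\nu m,\nu,1)g\big).$$
Rankin–Selberg theory and the Hecke relations give
$$\sum_{\nu,n\le X}\frac{|A(\nu,n)|^2}{\nu n}\ll X^\varepsilon.\tag{6.3}$$

Let $r\in[q^{-5},q]$. By (5.2), all variables below may be truncated at $q^{O(1)}$. In $F_{m,0}(D_r)$ we have $Y_2=my$. So (5.2), Cauchy–Schwarz and (6.3) give
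$$\sum_{m}|F_{m,0}(D_r)|^2\preccurlyeq y.\tag{6.4}$$
Similarly, using (6.2),
$$|\Theta_0|\preccurlyeq\sum_{\substack{\nu,m'\le q^{O(1)}\\q\mid m'}}\frac{|A(\nu,m')|}{\nu m'}+q^{-10}\preccurlyeq q^{-1/2}.$$
This is acceptable.

Put $\alpha_m=\overline{\Theta_m}$ for $m\ne0$, and $\alpha_0=0$. It remains to bound $\|\alpha\|^2=\sum_m\alpha_m\Theta_m$. By (5.3),
$$\|\alpha\|_*\preccurlyeq1.\tag{6.5}$$

For $m'\ne0$ substitute $\xi=m'r\sqrt y$. By (6.1), only $q^{-7}\le|\xi|\le q^\eta$ matters. With (6.4) we obtain
$$\|\alpha\|^2\preccurlyeq\sqrt y\,\|\alpha\|+\sup_{q^{-7}\le|\xi|\le q^\eta}\Big|\sum_{m\ne0}\alpha_mb_m\Big|+q^{-10},\tag{6.6}$$
where
$$b_m=\sum_{q\mid m',\ m'\xi>0}|m'|^{-2it}F_{m,m'}\big(D_{\xi/(m'\sqrt y)}\big).$$
Fix $\xi$ in this range.

**Step 2: Kloosterman sums.** Let $mm'\ne0$ and put $\rho=r\sqrt y=\xi/m'$. We compute $F_{m',m}(wD_r)$ from (5.1). The integral over $u_{13}$ selects the terms with $\nu c=m$. For these we use
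$$\gamma=n(\bar d/c)\begin{pmatrix}0&-1/c\\c&0\end{pmatrix}n(d/c).$$
Summing over $d$ unfolds the integral over $u_{12}$ to $\mathbb R$ and produces $S(n,m';|c|)$.

Modulo the centre, $wD_r=\mathrm{diag}(y,y/\rho,1)\,w$. Write the integration variable as $\rho v$. The argument of $W$ becomes
$$\mathrm{diag}\Big(\frac{\nu ny}{c\rho},\,my,\,1\Big)\ \iota\begin{pmatrix}0&-1\\1&v\end{pmatrix}\,w.$$
With $\langle v\rangle=\sqrt{1+v^2}$, the Iwasawa decomposition is
$$\begin{pmatrix}0&-1\\1&v\end{pmatrix}=n\Big(\frac{-v}{\langle v\rangle^2}\Big)\,\mathrm{diag}\big(\langle v\rangle^{-1},\langle v\rangle\big)\,k(v),\qquad k(v)=\frac1{\langle v\rangle}\begin{pmatrix}v&-1\\1&v\end{pmatrix}.$$
By (6.2) we conclude that
$$F_{m,m'}(D_r)=|\xi|\sum_{\nu c=|m|}\sum_{n\ne0}\frac{A(\nu,n)}{\nu|nm'|}\,S(n,m';c)\,I\Big(m,\frac{nm'}{c^2}\Big),\tag{6.7}$$
where
$$I(m,x)=\int_{\mathbb R}e(-vY_2-\xi v)\,W\big(Y_1,Y_2;\iota(k(v))w\big)\,dv,\qquad Y_1=my\langle v\rangle,\quad Y_2=\frac x{\xi\langle v\rangle^2}.$$
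By (5.2), these sums and integrals converge absolutely, also after summation over $m'$.

**Step 3: merging $n$ and $m'$.** Selberg's identity and its Möbius inverse read
$$S(n,m';c)=\sum_{g\mid(n,m',c)}g\,S\Big(\frac{nm'}{g^2},1;\frac cg\Big),\qquad S(k'q',1;c')=\sum_{g'\mid(k',q',c')}\mu(g')g'\,S\Big(\frac{k'}{g'},\frac{q'}{g'};\frac{c'}{g'}\Big).$$
Apply the first identity. Then apply the second with $q'=q/(q,g)$, which divides $m'/g$, and with $k'=nm'/(g^2q')$. Put
$$a=q'/g',\qquad k=k'/g',\qquad\ell=\nu gg'.$$
Then $a\mid q$, $(q/a)\mid\ell$, $ak=nm'/(gg')^2$ and $\nu n\mid\ell k$. The only condition involving $c$ is $gg'\mid c$. Renaming $c/(gg')$ as $c$, we obtain
$$b_m=\sum_{a\mid q}\frac{|\xi|}a\sum_{\substack{\ell c=|m|\\(q/a)\mid\ell}}\ \sum_{k\ne0}\frac{B_a(\ell,k)}{\ell|k|}\,S(k,a;c)\,I\Big(m,\frac{ak}{c^2}\Big).\tag{6.8}$$
The coefficients $B_a(\ell,k)$ are independent of $c$, and they satisfy $|B_a(\ell,k)|\le\tau(\ell)\sum_{\nu n\mid\ell k}|A(\nu,n)|$. By (6.3),
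$$\sum_{\ell\le L}\sum_{0<|k|\le K}|B_a(\ell,k)|^2\ll(LK)^{1+\varepsilon}.\tag{6.9}$$

**Step 4: the weight function.** Split the $v$-integral smoothly into parts supported on $v\ge-1$ and on $v\le1$. Put $v_1=v+2$ on the first part and $v_1=v-2$ on the second. Then $|v_1|\ge1$ and $|v_1|\asymp\langle v\rangle$. The phase in $I(m,ak/c^2)$ is
$$-vY_2-\xi v=\Big(-\frac{ak}{c^2\xi v_1}-\xi v_1\Big)+Y_2\,\frac{1\mp2v}{v_1}\pm2\xi.\tag{6.10}$$
The function $(1\mp2v)/v_1$ is bounded, and it remains bounded after applying any power of $v_1\partial_{v_1}$. So the last two terms of (6.10) can be absorbed into the amplitude without affecting (5.2).

Insert (6.8) into $\sum_m\alpha_mb_m$. Fix $a$ and all signs. Apply smooth dyadic partitions of unity localizing $\ell$, $c$, $|k|$, $|v_1|$ to within a factor $2$ of $L,Q,K,U\ge1$ respectively. Call the resulting piece $\mathcal B$. Set
$$H=\frac a{|\xi|U},\qquad X=-\frac{\operatorname{sgn}(\xi)\,U}{v_1}.$$
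The bracket in (6.10) equals $kHX/c^2+a/(HX)$, which is the phase of $J(k,c)$. Also
$$|Y_1|\asymp LQUy,\qquad|Y_2|\asymp\frac{HK}{Q^2U}.$$

Pieces in which $|Y_1|$ or $|Y_2|$ exceeds $q^\eta$ are negligible in total, by (5.2). There are $\preccurlyeq1$ remaining pieces, and all their parameters are $\ll q^{O(1)}$. Since $L\gg q/a$, they satisfy
$$\frac QH=\frac{QU|\xi|}a\preccurlyeq\frac1{qy},\qquad1+H\ll\frac q{|\xi|}.\tag{6.11}$$

The amplitude is a smooth compactly supported function of $(\ell/L,c/Q,|k|/K,X)$, and all its derivatives are $\ll(HK/(Q^2U))^{1/2}$. Separate the first three variables by Fourier inversion. Since $|\xi|U/a=1/H$, we find
$$|\mathcal B|\ll\frac Q{HLK}\Big(\frac{HK}{Q^2U}\Big)^{1/2}\sup_{\theta,\omega}\sum_{\substack{\ell\asymp L\\(q/a)\mid\ell}}\sum_{|k|\asymp K}|B_a(\ell,k)|\,\Big|\sum_{Q/2\le c\le2Q}\alpha_{\pm\ell c}\,e(\theta c)\frac{S(k,a;c)}cJ(k,c)\Big|.$$
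Here $\theta\in\mathbb R$, and $\omega$ is as in Theorem 3.

**Step 5: applying Theorem 3.** The sequence $\alpha_{\pm\ell c}\,e(\theta c)$, restricted to $[Q/2,2Q]$, has $\ell^2$-norm at most $\|\alpha\|$. Its $*$-norm is $\ll\log(2Q)\|\alpha\|_*\preccurlyeq1$, by (6.5). There are $O(La/q)$ values of $\ell$. So Cauchy–Schwarz, (6.9) and Theorem 3 give
$$|\mathcal B|^2\preccurlyeq\frac a{qHU}\Big(1+\frac QH\Big)\Big((1+H)^{17/36}\|\alpha\|^2+(1+H)^{1/9}\|\alpha\|\Big).$$
We have $a/(qHU)=|\xi|/q$. Using (6.11) and writing $\Gamma=1+1/(qy)$, we get
$$|\mathcal B|^2\preccurlyeq\Gamma\big(q^{-19/36}\|\alpha\|^2+q^{-8/9}\|\alpha\|\big).$$
Substituting into (6.6) and solving for $\|\alpha\|$ gives
$$\|\alpha\|^2\preccurlyeq y+\Gamma q^{-19/36}+\Gamma^{2/3}q^{-16/27}.$$
Since $16/27>19/36$, the proposition follows. $\square$

Integrate Proposition 9 against $y^{-2}dy$, and use (5.3) for $y\ge1$. For $q\ll M\le q^3$ this gives
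$$\int_{1/M}^\infty\int_0^1|\Theta|^2\,d\mu\preccurlyeq q^{17/36}\Big(\frac Mq\Big)^2.\tag{6.12}$$

## 7. Proofs of Theorems 1 and 2

Let $\mathrm{ht}(z)=\max_{\gamma\in\mathrm{SL}_2(\mathbb Z)}\operatorname{Im}\gamma z\ge\sqrt3/2$. Both $\mathrm{ht}(z)$ and $\mathrm{ht}(qz)$ are $\Gamma_0(q)$-invariant.

Given $z=x+iy$, choose a reduced basis $v_i=c_iqz+d_i$ $(i=1,2)$ of the lattice $\mathbb Zqz+\mathbb Z$. Then
$$(d_1,d_2)=1,\qquad|v_1|^2=\frac{qy}{\mathrm{ht}(qz)},\qquad|v_2|^2\ll qy\,\mathrm{ht}(qz).\tag{7.1}$$
A primitive lattice vector $v=cqz+d$ with $(d,q)=1$ comes from the bottom row of some $\gamma\in\Gamma_0(q)$. For this $\gamma$ we have $\operatorname{Im}\gamma z=y/|v|^2$.

**Lemma 10.** For $f\in\mathcal F(q)$ and $T\ge\frac12$,
$$\int_{\mathrm{ht}(qz)\ge T}|f|^2\,d\mu\preccurlyeq\frac qT.$$
In particular, $\|f\|^2\preccurlyeq q$.

*Proof.* The Fricke involution preserves $|f|$ and exchanges $\mathrm{ht}(qz)$ with $\mathrm{ht}(z)$. So we may integrate over $\mathrm{ht}(z)\ge T$ instead.

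Let $W_p$ be the local Whittaker newvector of $f$, with $W_p(\mathrm{diag}(p^j,1))=\lambda_f(p^j)p^{-j/2}$ for $j\geq0$. Using the Haar probability measure, put
$$\mu_p(j)=\int_{\mathrm{GL}_2(\mathbb Z_p)}|W_p(\mathrm{diag}(p^j,1)k)|^2\,dk.$$
By the adelic Fourier expansion and Parseval, our integral is at most
$$[\mathrm{SL}_2(\mathbb Z):\Gamma_0(q)]\sum_{n\in\mathbb Q^\times}\prod_p\mu_p(\operatorname{ord}_pn)\int_T^\infty|W_f(ny)|^2\frac{dy}{y^2}.$$
Since $y^{-1}\ll T^{-1}y^\varepsilon$ for $y\ge T$, this is
$$\ll\frac{q^{1+\varepsilon}}T\prod_p\sum_{j\in\mathbb Z}\mu_p(j)p^{-j\varepsilon}.$$

The primes $p\nmid q$ contribute at most $\sum_n\lambda_f(n)^2n^{-1-\varepsilon}\ll q^\varepsilon$, by Iwaniec's bound [Iw].

Suppose $p^e\,\|\,q$. Every translate of $W_p$ by $\mathrm{GL}_2(\mathbb Z_p)$ is fixed by the principal congruence subgroup of level $p^e$. Hence $\mu_p(j)=0$ for $j<-e$. By the invariance of the Kirillov norm,
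$$\sum_j\mu_p(j)=\sum_{j\ge0}\lambda_f(p^j)^2p^{-j}\le2.$$
The local factor is therefore at most $2p^{e\varepsilon}$, and the lemma follows. $\square$

**Proof of Theorem 1.** Let $\frac12\le T\le q$, and suppose that $\mathrm{ht}(qz)\sim T$. Since $(d_1,d_2)=1$, at least $J\varphi(q)/q-\tau(q)$ of the integers $1\le j\le J$ satisfy $(d_2+jd_1,q)=1$. For a suitable $J\asymp q^\eta T$ there are at least $T$ such $j$. For each of them, (7.1) gives
$$|v_2+jv_1|^2\ll q^{1+2\eta}yT.$$
So $z$ has at least $T$ images under $\Gamma_0(q)$ in the strip $0\le x<1$, $y\ge1/M$, counted with multiplicity, where $M\asymp q^{1+2\eta}T$. By (6.12),
$$\int_{\mathrm{ht}(qz)\sim T}|\Theta|^2\,d\mu\preccurlyeq\frac1T\cdot q^{17/36}T^2=q^{17/36}T.$$

By Cauchy–Schwarz and Lemma 10, this region contributes
$$\preccurlyeq\big(q^{17/36}T\cdot q/T\big)^{1/2}=q^{53/72}$$
to $\langle\Theta,f\rangle$. The region $\mathrm{ht}(qz)>q$ contributes $\preccurlyeq q^{1/2}$, by (5.3) and Lemma 10, since the total volume is $\preccurlyeq q$.

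Summing over dyadic $T$ and using (5.4), we obtain
$$|L(\tfrac12+it,\pi\times f)|\preccurlyeq q^{53/72}=q^{3/4-1/72}.\qquad\square$$

**Proof of Theorem 2.** Let $q$ be prime. The region $\mathrm{ht}(z)>q$ has volume $O(1)$, so by (5.3) it contributes $\preccurlyeq1$ to $\|\Theta\|^2$.

Suppose that $\mathrm{ht}(z)\le q$. We claim that $z$ has an image under $\Gamma_0(q)$ with imaginary part $\gg1/q$.

- If $q\nmid d_1$, the vector $v_1$ gives such an image.
- If $q\mid d_1$, then $|v_1|^2\ge q^2y/\mathrm{ht}(z)\ge qy$, so $\mathrm{ht}(qz)\le1$. As $q\nmid d_2$, the vector $v_2$ gives such an image.

Hence (6.12) with $M\asymp q$ yields $\|\Theta\|^2\preccurlyeq q^{17/36}$. By Bessel's inequality and Lemma 10,
$$\sum_f|\langle\Theta,f\rangle|^2\preccurlyeq q\,\|\Theta\|^2\preccurlyeq q^{3/2-1/36},$$
where $f$ runs over the forms of weight $\kappa$ in $\mathcal F(q)$. Summing over the finitely many choices of $F$ and using (5.4) completes the proof. $\square$

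## References

- [AK+] K. Aggarwal, S. Kumar, C.-H. Kwan, W. H. Leung, J. Li, M. P. Young, *Level aspect subconvexity for GL(2)×GL(2) L-functions*, arXiv:2412.12410.
- [AS] A. Adolphson, S. Sperber, *Exponential sums and Newton polyhedra: cohomology and estimates*, Ann. of Math. 130 (1989).
- [Bl] V. Blomer, *Subconvexity for twisted L-functions on GL(3)*, Amer. J. Math. 134 (2012).
- [BK] V. Blomer, R. Khan, *Twisted moments of L-functions and spectral reciprocity*, Duke Math. J. 168 (2019).
- [Co] J. Cogdell, *Lectures on L-functions, converse theorems, and functoriality for GL(n)*, Fields Inst. Monogr. 20 (2004).
- [DL] J. Denef, F. Loeser, *Weights of exponential sums, intersection cohomology, and Newton polyhedra*, Invent. Math. 106 (1991).
- [DFI] W. Duke, J. Friedlander, H. Iwaniec, *Bilinear forms with Kloosterman fractions*, Invent. Math. 128 (1997).
- [Ga] P. X. Gallagher, *A large sieve density estimate near σ = 1*, Invent. Math. 11 (1970).
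- [HY] P. Humphries, L. Yang, *Rankin–Selberg subconvexity via spectral reciprocity*, arXiv:2606.11451.
- [Iw] H. Iwaniec, *The spectral growth of automorphic L-functions*, J. Reine Angew. Math. 428 (1992).
- [Ja] H. Jacquet, *Distinction by the quasi-split unitary group*, Israel J. Math. 178 (2010).
- [JS] H. Jacquet, J. Shalika, *On Euler products and the classification of automorphic representations I*, Amer. J. Math. 103 (1981).
- [Kh] R. Khan, *On the subconvexity problem for GL(3)×GL(2) L-functions*, arXiv:1107.2042.
- [Ku] S. Kumar, *Subconvexity bounds for GL(3)×GL(2) L-functions in GL(2) spectral aspect*, J. Eur. Math. Soc. 27 (2025).
- [KMS] S. Kumar, R. Munshi, S. K. Singh, *Subconvexity bound for GL(3)×GL(2) L-functions: hybrid level aspect*, Algebra Number Theory 18 (2024).
- [Li] X. Li, *Bounds for GL(3)×GL(2) L-functions and GL(3) L-functions*, Ann. of Math. 173 (2011).
- [Mi] P. Mitra, *The subconvexity problem for symmetric square L-functions in level aspect*, arXiv:2609.04155.
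- [Mu1] R. Munshi, *Subconvexity for GL(3)×GL(2) L-functions in t-aspect*, J. Eur. Math. Soc. 24 (2022).
- [Mu2] R. Munshi, *Subconvexity for GL(3)×GL(2) in GL(2) level aspect*, MR5049991.
- [Nu] R. Nunes, *Spectral reciprocity via integral representations*, Algebra Number Theory 17 (2023).
- [Sh] P. Sharma, *Subconvexity for GL(3)×GL(2) twists* (with an appendix by W. Sawin), arXiv:1906.09493.
- [Ya] L. Yang, *Spectral reciprocity: a Fourier-analytic approach*, arXiv:2512.03305.
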